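\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\hh}{\hat h}
\newcommand{\eps}{\varepsilon}
\newcommand{\slope}{\operatorname{sl}}
\renewcommand{\phi}{\varphi}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\title[Distribution of small and periodic curves]{Distribution of small and periodic curves in families of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limit distribution, in the complex topology, of points of small canonical height for a non-isotrivial rational map over the function field of a complex curve. Such points are curves in the total space of a family. If the map is not conjugate to a polynomial, their normalized currents of integration tend to the Green current. Only the geometric height is assumed small, and no average is taken over automorphisms of the field of constants. For polynomials this statement fails, and we show that every limit is a superposition of currents carried by the level sets of the escape rate. We deduce that, in every non-isotrivial family, the individual irreducible components of the dynatomic curves become equidistributed on every fiber.
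\end{abstract}

\maketitle

\section{Introduction}

We investigate how a curve of small dynamical height is distributed in the total space of a family of rational maps. The problem already arises for periodic points. Let $f_t(z)$ be a rational function of degree $d\ge2$ in $z$ whose coefficients are rational in $t$. For fixed $t$, the solutions of $f_t^n(z)=z$ become equidistributed with respect to the measure of maximal entropy $\mu_t$ \cite{Ly}. Now factor this equation over $\C(t)$ and keep a single irreducible factor. Do its roots have the same limit distribution? For $z^2+t$ the factors are known \cite{Bo}, but in a general family they are not. If $f_t$ does not depend on $t$, they are linear and the answer is no. We shall see that the answer is yes whenever the family moves in moduli space.

Periodic curves are examples of curves of height zero, and the question makes sense for all curves of small height. Let $B$ be a smooth connected complex algebraic curve, $K=\C(B)$ and $X=B\times\PP^1$. A \emph{family} is an algebraic morphism $f(t,z)=(t,f_t(z))$ of $X$ with $\deg f_t=d\ge2$. It is \emph{isotrivial} if all the $f_t$ are M\"obius conjugate. Its \emph{Green current} is
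$$T=\lim_{m\to\infty}d^{-m}(f^m)^*\omega,$$
where $\omega$ is the Fubini--Study form of mass one on $\PP^1$. The slices of $T$ are the measures $\mu_t$. A \emph{horizontal curve} is a reduced closed algebraic curve $C\subset X$ with no component in a fiber. We write $\deg C$ for its degree over $B$, and put
$$\hh(C)=\frac1{\deg C}\int_X T\wedge[C].$$
When $C$ is the closure of a point of $\PP^1(\bar K)$, this is the canonical height of that point over the function field $K$ \cite{CS}. We call a sequence of horizontal curves $C_n$ \emph{small} if $\hh(C_n)\to0$ and either $\deg C_n\to\infty$ or the $C_n$ are irreducible and pairwise distinct. Our first result is:

\begin{theo}\label{main}
Let $f$ be a non-isotrivial family which is not conjugate over $\bar K$ to a polynomial. Then for every small sequence,
$$\frac{[C_n]}{\deg C_n}\longrightarrow T$$
weakly as currents on $X$.
\end{theo}

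In particular, if an open set $U\subset X$ meets the support of $T$, there is an $\eps>0$ such that only finitely many irreducible horizontal curves of height less than $\eps$ avoid $U$.

Polynomials really are an exception. For a family of polynomials, let $G(t,z)=\lim d^{-m}\log^+|f_t^m(z)|$ be the escape rate, and set
$$T_r=T-dd^c\min(G,r),\qquad 0\le r\le\infty .$$
This is a positive closed current carried by $\{G=r\}$. We have $T_0=T$ and $T_\infty=[B\times\{\infty\}]$.

\begin{theo}\label{poly}
Let $f$ be a non-isotrivial family of polynomials. For a small sequence, every limit of $[C_n]/\deg C_n$ has the form $\int T_r\,d\lambda(r)$, with $\lambda$ a probability measure on $[0,\infty]$. Each $T_r$ is the limit of some small sequence. If the $C_n$ are preperiodic, then $[C_n]/\deg C_n\to T$.
\end{theo}

Convergence of currents gives no information about any prescribed fiber. For periodic curves we can nevertheless treat every fiber, which answers the opening question. Let $\nu_{C,t}$ be the probability measure giving equal weight to the points of $C$ over $t$, counted with multiplicity.

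\begin{theo}\label{periodic}
Let $f$ be any non-isotrivial family. Let $C_n$ be pairwise distinct irreducible components of the curves $\{f_t^N(z)=z\}$, $N\ge1$. Then $\nu_{C_n,t}\to\mu_t$ for every $t\in B$.
\end{theo}

The proofs have two parts. We first show, by an estimate for discriminants, that any limit of a small sequence is $T+dd^c\phi$ with $\phi$ bounded above on the whole of $X$. We then apply the following Liouville theorem.

\begin{theo}\label{liouville}
Let $f$ be non-isotrivial, and let $u$ be a $T$-pluri\-sub\-harmonic function on $X$ which is bounded above. If $f$ is not conjugate over $\bar K$ to a polynomial, then $u$ is constant. If $f$ is a family of polynomials, then
$$u=\mathrm{const}-\int\min(G,r)\,d\lambda(r)$$
for a probability measure $\lambda$ on $[0,\infty]$.
\end{theo}

The main point in its proof is that a bounded $T$-plurisubharmonic function is determined by its values on one curve of positive height (Proposition~\ref{unique}). Applied to a critical curve, this forces $u$ to factor through rational maps of arbitrarily large degree.

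Let us compare these statements with earlier work. Equidistribution of small points goes back to Szpiro, Ullmo and Zhang \cite{SUZ}. For rational maps it is due to Baker--Rumely \cite{BR}, Chambert-Loir \cite{CL} and Favre--Rivera-Letelier \cite{FRL}; see Faber \cite{Fa} and Gubler \cite{Gu} for function fields. All places of $K$ are non-archimedean, so over $K$ these theorems concern Berkovich spaces. At a parameter $t\in B$ they say only that the atoms of $\nu_{C_n,t}$ become small.

The previous general results in the complex topology are arithmetic. They begin with Moriwaki \cite{Mo}; see \cite{CM,GSYY} for later developments. The form closest to Theorem~\ref{main} is the one used by Ji and Xie \cite[Theorem~7.2]{JX} to study the genus and gonality of small curves (see also \cite{JSX}). There the family is defined over a finitely generated field $k$, the arithmetic height of $C_n$ tends to zero, and the conclusion concerns the average of all the $\operatorname{Gal}(\bar k/k)$-conjugates of $C_n$. Theorem~\ref{main} needs only the geometric height and applies to each curve separately. We are not aware of an earlier result of this kind for general families, even for periodic curves.

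Several of our tools are borrowed. The treatment of divisors by compactness of their potentials and Hartogs' lemma follows Forn\ae ss--Sibony \cite{FS} and Shiffman--Zelditch \cite[Lemma~1.4]{SZ}. The regularization in Lemma~\ref{disc} is that of \cite{FRL}. The Hodge index theorem is a familiar tool for currents in isotropic classes \cite{Ca}, and currents directed by the Betti foliation were used for small points of abelian varieties in \cite{CGHX}. We also rely on theorems of Baker, McMullen and Pakovich, recalled in \S\ref{algebraic}.

\section{Background}

\subsection{Notation}\label{notation}

We normalize $dd^c$ by $dd^c\log|z|=\delta_0$ and write $\pi$ for projections to the base. A function $u\not\equiv-\infty$ is $T$-plurisubharmonic ($T$-psh) if its sum with any local potential of $T$ is psh. We then put $T_u=T+dd^cu$. A \emph{base change} replaces $B$ by a Zariski open subset of a finite cover. It preserves non-isotriviality and positivity of heights.

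Write $B=\bar B\setminus\Sigma$ with $\bar B$ projective. In our global estimates we first remove finitely many points from $B$, so that $\Sigma\ne\emptyset$ and $f_t$ has a homogeneous lift $F_t$ whose coefficients are regular on $B$ and whose resultant does not vanish. Fix a smooth function $\Lambda\ge1$ on $B$ which equals $\log(1/|t_s|)$ near each $s\in\Sigma$, where $t_s$ is a local coordinate. The letter $c$ denotes positive constants depending only on these data.

For $z=[Z]$, let $\gamma_m(t,z)=d^{-m}\log\|F_t^m(Z)\|-\log\|Z\|$, so that $\gamma_m=\sum_{j<m}d^{-j}\gamma_1\circ f^j$. We have $|\gamma_1|\le c\Lambda$, and the spherical Lipschitz constants of $f_t$ and $\gamma_1(t,\cdot)$ are at most $e^{c\Lambda(t)}$. Hence $\gamma_m$ tends to a continuous function $\gamma$, and
\begin{equation}\label{gamma}
|\gamma-\gamma_m|\le c\,d^{-m}\Lambda,\qquad
\operatorname{Lip}\gamma_m(t,\cdot)\le e^{cm\Lambda(t)} .
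\end{equation}
Put $\omega_m=\omega+dd^c\gamma_m=d^{-m}(f^m)^*\omega$ and $\cG(t,Z)=\gamma(t,z)+\log\|Z\|$. Then
$$T=\omega+dd^c\gamma,\qquad f^*T=d\cdot T,\qquad T\wedge T=0,$$
the last because $\omega_m\wedge\omega_m=0$. If $\alpha$ is a family of maps of degree $a$ with $\alpha\circ f=f'\circ\alpha$, then $\alpha^*\omega-a\omega$ has a bounded potential locally over $B$. Therefore
\begin{equation}\label{semi}
\alpha^*T_{f'}=a\,T_f,\qquad \hh_{f'}\circ\alpha=a\,\hh_f \ \text{ on }\PP^1(\bar K).
\end{equation}

\subsection{Potential theory on the base and on the fibers}

On the base we use Jensen's formula in the following form.

\begin{lem}\label{jensen}
Let $v\in L^1_{loc}(B)$ satisfy $v\le c'\Lambda$ for some $c'$, and $dd^cv\ge-\eta$ for a finite positive measure $\eta$. Then the mean of $v$ on $\{|t_s|=r\}$, divided by $\log(1/r)$, has a finite limit $\slope_s(v)$ as $r\to0$, and
$$\int_Bdd^cv=\sum_{s\in\Sigma}\slope_s(v).$$
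\end{lem}

Indeed, the second derivative of this mean with respect to $\log(1/r)$ has negative part of finite mass. So the first derivative has a limit, which is finite by the upper bound, and the identity is Stokes' theorem. Applied on the normalization of a horizontal curve $C$, the lemma and (\ref{gamma}) give $\int_CT=\lim\int_C\omega_m$. This identifies $\hh$ with the canonical height. Recall also that a bounded subharmonic function on $B$ is constant.

Let $\mu$ be a probability measure on $\PP^1$ with continuous local potentials. We need three standard facts about $\mu$-subharmonic functions.
\begin{itemize}
\item[(P1)] Those normalized by $\sup u=0$, or by $\int u\,d\mu=0$, form a compact subset of $L^1$ on which $\int e^{-u}\omega$ is bounded. The integral $\int u\,d\mu$ is continuous under $L^1$ convergence.
\item[(P2)] If $u_n\to u$ in $L^1$, then $\limsup u_n=u$ outside a polar set. Moreover $\limsup\sup_Qu_n\le\sup_Qu$ for compact $Q$ (Hartogs' lemma, which holds in any dimension).
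\item[(P3)] If $u\ge v$ are bounded and $u=v$ almost everywhere for $\mu_v=\mu+dd^cv$, then $u=v$.
\end{itemize}
The last holds on any compact connected Riemann surface, since
$$\int d(u-v)\wedge d^c(u-v)=\int(u-v)(\mu_v-\mu_u)\le0.$$

\subsection{Two algebraic results}\label{algebraic}

A \emph{flexible Latt\`es map} is the quotient by $\pm1$ of a map $x\mapsto nx+x_0$ of an elliptic curve, where $n\in\Z$ and $2x_0=0$. All its critical points are preperiodic.

\begin{theo}[\cite{Ba,Mc}]\label{mcmullen}
If $f$ is non-isotrivial and all its critical points in $\PP^1(\bar K)$ have height zero, then $f$ is a flexible Latt\`es map over $\bar K$.
\end{theo}

Here Baker's theorem shows that the critical points are preperiodic. The family is therefore stable, and McMullen's classification of stable algebraic families applies.

An \emph{elementary transformation} replaces a rational map $\beta\circ\alpha$ by $\alpha\circ\beta$.

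\begin{theo}[{\cite[Theorem 1.1]{Pa}}]\label{pakovich}
Starting from a complex rational map of degree at least two which is not a flexible Latt\`es map, chains of elementary transformations produce only finitely many conjugacy classes.
\end{theo}

We may use this over $\bar K$, which is isomorphic to $\C$ as an abstract field.

\section{Potentials of small curves}

In this section we derive Theorems \ref{main} and \ref{poly} from Theorem~\ref{liouville}.

\subsection{The potential of a curve}\label{potential}

Let $[z,w]=|Z\wedge W|/(\|Z\|\|W\|)$ be the chordal distance. The Green function of $\mu_t$ is
$$g_t(z,w)=\log[z,w]-\gamma(t,z)-\gamma(t,w)+\frac{\log|\operatorname{Res}F_t|}{d(d-1)} .$$
It does not depend on the lift, so it is defined for all $t$ in the original base. It satisfies $\int g_t(z,w)\,d\mu_t(z)=0$ by DeMarco's capacity formula \cite{DeM,BR}. Under the conventions of \S\ref{notation}, $|g_t(z,w)-\log[z,w]|\le c\Lambda(t)$.

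Let $C$ be a horizontal curve of degree $D$, with points $x_1,\dots,x_D$ over $t$. We set
$$\phi_C(t,z)=\frac1D\sum_ig_t(z,x_i),\qquad
e_C(t)=\frac1{D^2}\sum_{i\ne j}g_t(x_i,x_j),$$
and $\eta_C=D^{-1}\pi_*(T\wedge[C])$. The measure $\eta_C$ has mass $\hh(C)$. Locally over $B$, the curve is defined by a binary form $\prod_i(Z\wedge X_i)$ with holomorphic coefficients, and $D^{-1}\sum_i\cG(t,X_i)$ is a continuous potential of $\eta_C$. The Poincar\'e--Lelong formula, applied to this form and to its discriminant, gives
\begin{equation}\label{PL}
\frac{[C]}D=T+\pi^*\eta_C+dd^c\phi_C,\qquad dd^ce_C\ge-2\eta_C .
\end{equation}

Now let $\hh(C_n)\to0$, and write $D_n,\phi_n,e_n,\eta_n$ for the corresponding objects. The $\phi_n(t,\cdot)$ are bounded above and bounded in $L^1$, locally uniformly in $t$. On a small disc in $B$, the logarithmic potential $\zeta_n$ of $\eta_n$ is nonpositive and tends to $0$ in $L^1$, and $\phi_n+\zeta_n$ is $T$-psh. So every subsequence has a further subsequence such that
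\begin{equation}\label{limit}
\phi_n\to\phi\ \text{ in }L^1_{loc}(X),\qquad
\phi_n(t,\cdot)\to\phi(t,\cdot)\ \text{ in }L^1\text{ for a.e. }t,
\end{equation}
where $\phi$ is $T$-psh. By (\ref{PL}) and (P1),
\begin{equation}\label{limit2}
\frac{[C_n]}{D_n}\to T+dd^c\phi,\qquad \int\phi(t,\cdot)\,d\mu_t=0\ \text{ for a.e. }t .
\end{equation}

\subsection{Discriminant estimate}

A priori $\phi$ may grow like $\Lambda$ near $\Sigma$. To rule this out we bound $\phi_C$ in terms of $e_C$, uniformly as $f_t$ degenerates.

\begin{lem}\label{disc}
For every horizontal curve $C$ of degree $D$ and every $m\ge1$,
$$\sup_z\phi_C(t,z)\le-m^2e_C(t)+c\Big(\frac1m+\frac{m^2}{d^m}+\frac{m^3}D\Big)\Lambda(t)+cm^2 .$$
\end{lem}

\begin{proof}
Fix $t$. By (\ref{gamma}) we can choose $\delta=e^{-cm\Lambda}\le\frac12$ so that the values of $\gamma(t,\cdot)$ at two points at distance $\delta$ differ by at most $1+cd^{-m}\Lambda$. Put $\kappa=2+cd^{-m}\Lambda$. Let $\sigma_w$ be the uniform probability measure on the circle of chordal radius $\delta$ about $w$. Rotating $w$ to $0$ and applying Jensen's formula, we find
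$$\int\log[z,\cdot]\,d\sigma_w\ge\max(\log[z,w],\log\delta)-1 .$$
Hence $\int g_t(z,\cdot)\,d\sigma_w\ge\max(g_t(z,w)-\kappa,-cm\Lambda)$.

Write $\langle\sigma,\sigma'\rangle=-\iint g_t\,d\sigma\,d\sigma'$. Using the last inequality in both variables gives
$$\langle\sigma_z,\sigma_w\rangle\le\min\big(2\kappa-g_t(z,w),\ cm\Lambda\big).$$
For $\nu=D^{-1}\sum\sigma_{x_i}$ it follows that
$$\langle\nu,\nu\rangle\le-e_C(t)+2\kappa+\frac{cm\Lambda}D,\qquad
\phi_C(t,z)\le2\kappa-\langle\sigma_z,\nu\rangle .$$
The pairing is positive semidefinite on signed measures with bounded potentials, because $\langle\sigma,\sigma\rangle$ is the logarithmic energy of the measure $\sigma-\sigma(\PP^1)\mu_t$, which has mass zero. Therefore
$$-\langle\sigma_z,\nu\rangle\le m^{-2}\langle\sigma_z,\sigma_z\rangle+m^2\langle\nu,\nu\rangle,$$
and the lemma follows.
\end{proof}

\subsection{Limits of small sequences}

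\begin{prop}\label{bounded}
If $(C_n)$ is small, every limit $\phi$ in (\ref{limit}) is bounded above on $X$.
\end{prop}

\begin{proof}
We may shrink $B$ as in \S\ref{notation}. We may also assume $D_n\to\infty$. Indeed, if the $C_n$ are irreducible and distinct, we replace $C_n$ by $C_1\cup\dots\cup C_n$ along the given subsequence. The new heights and potentials are weighted averages of the old ones, and have the same limits.

Choose a disc $\Delta\subset B$ and $A\ge0$ with $g_t\le A$ for $t\in\Delta$. Put
$$N_n(t)=\int\max(\phi_n(t,\cdot)-A,0)\,d\mu_t ,$$
and define $N(t)$ in the same way from $\phi$. By (P1) and dominated convergence, $N_n\to N$ in $L^1_{loc}(B)$.

Locally over $B$ we have $N_n+\zeta_n=\pi_*(uT)$, where $u=\max(\phi_n+\zeta_n-A,\zeta_n)$ is locally bounded and $T$-psh. Since $dd^c(uT)=T_u\wedge T\ge0$, the measure $dd^cN_n+\eta_n$ is positive. We now estimate its mass. We have $0\le N_n(t)\le\sup_z\phi_n(t,z)$. By (\ref{PL}) and Lemma~\ref{jensen}, $\sum_s\slope_s(e_n)\ge-2\hh(C_n)$. Taking circle means in Lemma~\ref{disc} and applying Lemma~\ref{jensen} to $N_n$, we obtain
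$$\int_B(dd^cN_n+\eta_n)\le(2m^2+1)\hh(C_n)+c\Big(\frac1m+\frac{m^2}{d^m}+\frac{m^3}{D_n}\Big).$$
Let $n\to\infty$ and then $m\to\infty$. We conclude that $dd^cN=0$.

Since $N$ vanishes on $\Delta$, it vanishes almost everywhere on $B$. By (P3), $\max(\phi(t,\cdot)-A,0)=0$ for almost every $t$. Thus $\phi\le A$ almost everywhere, and hence everywhere.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{poly}]
Apply Theorem~\ref{liouville} to a limit $\phi$. In the setting of Theorem~\ref{main} it is constant, so by (\ref{limit2}) the only limit current is $T$. For polynomials we get $T+dd^c\phi=\int T_r\,d\lambda(r)$. Every irreducible preperiodic curve other than $B\times\{\infty\}$ lies in $\{G=0\}$. So for preperiodic curves the limit is carried by this set, and $\lambda=\delta_0$.

It remains to realize $T_r$. Choose constants $a_n\to\infty$ with $d^{-n}\log|a_n|\to r$, such that $a_n$ is not a critical value of $f^n$ over $\bar K$. The curve $C_n=\{f_t^n(z)=a_n\}$ has degree $d^n$ and height $d^{-n}\hh(B\times\{a_n\})$. Constant sections have bounded height, by (\ref{gamma}) and Lemma~\ref{jensen}, so the sequence is small. On $C_n$ we have $G=d^{-n}G(t,a_n)\to r$, locally uniformly in $t$. Every limit is therefore carried by $\{G=r\}$ and equals $T_r$.
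\end{proof}

\section{Periodic curves}

We now prove Theorem~\ref{periodic}. Periodic curves have height zero, so $\eta_n=0$ and the $\phi_n$ are $T$-psh. By Theorems \ref{main} and \ref{poly} and the normalization in (\ref{limit2}), $\phi_n\to0$ in $L^1_{loc}(X)$. (If $f$ is only conjugate to a polynomial, we identify the limit $\phi$ after a base change.) Since $\mu_t$ has no atoms, (\ref{limit}) also shows that $D_n\to\infty$.

Fix $t_0\in B$, and let $J$ be the Julia set of $f_{t_0}$. Pass to a subsequence along which $\phi_n(t_0,\cdot)\to\psi$ in $L^1$ and $\phi_n(t,\cdot)\to0$ in $L^1$ for almost every $t$. Then $\nu_{C_n,t_0}\to\nu=\mu_{t_0}+dd^c\psi$, and $\psi=\int g_{t_0}(\cdot,w)\,d\nu(w)$. We must show that $\nu=\mu_{t_0}$. Let $\Delta$ be a small disc centered at $t_0$. By Hartogs' lemma, $\eps_n=\sup_{\Delta\times\PP^1}\phi_n\to0$. In particular $\psi\le0$.

We claim that $\psi=0$ on $J$. If not, (P2) gives $\delta>0$ and a disc $U$ meeting $J$ such that $\phi_n(t_0,\cdot)\le-\delta$ on $U$ for large $n$. Take a repelling periodic point in $U$ which is on no critical orbit, and a homoclinic orbit of this point. They provide a disc $V\subset U$, an integer $N$, and two univalent branches of $f_{t_0}^{-N}$ near $\bar V$ which map $\bar V$ to disjoint compact subsets of $V$. After shrinking $\Delta$, these branches persist for $t\in\Delta$. Each itinerary $a\in\{0,1\}^{\mathbb N}$ then defines a holomorphic map $z_a:\Delta\to V$.

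The orbit of $z_a(t)$ under $f_t^N$ stays in $V$. So along the graph of $z_a$, the potential $d^{-Nj}\log\|F_t^{Nj}(Z)\|$ differs from a harmonic function by $O(d^{-Nj})$, and $T$ restricts to zero on the graph. If $a$ is not periodic, the graph also avoids every $C_n$. By (\ref{PL}), the function $\eps_n-\phi_n(t,z_a(t))$ is then harmonic and nonnegative on $\Delta$. It is at least $\delta$ at $t_0$. Harnack's inequality gives
$$\limsup_n\phi_n(t,z_a(t))\le-\delta/3\qquad\text{for all }t\in\tfrac12\Delta .$$
For fixed $t$, the points $z_a(t)$ form a Cantor set of positive Hausdorff dimension, and only countably many itineraries are periodic. The inequality thus holds on a non-polar subset of the fiber. This contradicts (P2) at any $t\in\frac12\Delta$ with $\phi_n(t,\cdot)\to0$, and proves the claim.

The Fatou set of $f_{t_0}$ contains only finitely many periodic points. None is parabolic, so each is at most a simple root of $f_{t_0}^N(z)=z$ for every $N$. Each therefore has mass at most $1/D_n$ for $\nu_{C_n,t_0}$, and $\nu$ is carried by $J$. Consequently
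$$\iint g_{t_0}\,d\nu\,d\nu=\int\psi\,d\nu=0 .$$
By the energy principle \cite{BR}, the only probability measure with this property is $\mu_{t_0}$. \qed

\section{Bounded plurisubharmonic functions}

We turn to Theorem~\ref{liouville}. It is necessary to work on covers of $X$. In \S\ref{closedsec} and \S\ref{uniquesec}, $W\to B$ is a smooth projective family of connected curves and $p:W\to X$ is a finite morphism over $B$, of degree $k$. We write $T$ also for $p^*T$, and $\cP(W)$ for the set of bounded $T$-psh functions on $W$. Products of currents are those of Bedford and Taylor; see \cite[Chapter III]{De}.

\subsection{A family of closed currents}\label{closedsec}

\begin{lem}\label{closed}
If $u,v\in\cP(W)$, then $\pi_*(uT_v)$ is constant and the current $uT_v$ is closed.
\end{lem}

\begin{proof}
The distribution $\pi_*(uT_v)$ is the bounded function obtained by integrating $u$ against the slices of $T_v$. Its $dd^c$ equals $\pi_*(T_u\wedge T_v-T\wedge T_v)$. For $v=0$ this is positive, since $T\wedge T=0$. The function is then constant, so $T_u\wedge T=0$ for all $u\in\cP(W)$. The same argument now applies to general $v$. It shows that $\pi_*(uT_v)$ is constant and $dd^cu\wedge T_v=0$.

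After adding a constant and multiplying by a small positive number, we may assume $0\le u\le\frac12$. Then $u^2\in\cP(W)$, and
$$du\wedge d^cu\wedge T_v=\tfrac12dd^c(u^2)\wedge T_v-u\,dd^cu\wedge T_v=0 .$$
Locally write $u$ as a difference of bounded psh functions, and let $u_j$ be its regularizations by convolution. By Bedford--Taylor convergence, $du_j\wedge d^cu_j\wedge T_v\to0$. The Cauchy--Schwarz inequality gives $du_j\wedge T_v\to0$, that is, $d(uT_v)=0$.
\end{proof}

\subsection{Curves of uniqueness}\label{uniquesec}

\begin{prop}\label{unique}
Let $R\subset W$ be an irreducible curve dominating $B$ with $\int_RT>0$. If $u,v\in\cP(W)$ agree on $R$, then $u=v$.
\end{prop}

\begin{proof}
By comparing each function with $\max(u,v)$, we may assume $0\le u-v\le M$. By Lemma~\ref{closed},
$$\Theta=(u-v)T_v$$
is closed, and $0\le\Theta\le MT_v$. Write $\pi_*\Theta=ak$, where $0\le a\le M$. It suffices to prove that $a=0$, since (P3) then gives $u=v$ on almost every fiber.

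\smallskip\noindent\emph{Step 1: $\Theta\wedge[R]=0$ on $W$.}
The local potentials of $\Theta$ and $MT_v-\Theta$ are psh with locally bounded sum, so both are locally bounded. Let $P$ be a local equation of $R$, and $\ell_j=\frac12\log(|P|^2+1/j)$. Since $\ell_j$ is smooth,
$$\Theta\wedge dd^c\ell_j=(u-v)\,T_v\wedge dd^c\ell_j .$$
The $\ell_j$ decrease to $\log|P|$, and all other potentials are locally bounded. We may therefore pass to the limit by Demailly's continuity theorem \cite[III.4.5 and III.4.9]{De}. (Applying it on $W\times\C$ allows for the three psh factors on the right.) We get $\Theta\wedge[R]=(u-v)\,T_v\wedge[R]=0$.

\smallskip\noindent\emph{Step 2: compactification.}
A \emph{model} is a smooth projective surface $Y\to\bar B$ whose restriction over $B$ is $W$. Let $\Phi$ be the class of a fiber. We call $Y$ \emph{$m$-adapted} if the map $W\to\PP^1$ given by $f^m\circ p$ extends to $Y$. Every model is dominated by an $m$-adapted one. On such a model $p^*\omega_m$ is smooth and semipositive, and its class $L$ satisfies $L^2=0$ and $L\cdot\Phi=k$.

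On $W$ we have $T_v=p^*\omega_m+dd^c\rho$, where $|\rho|\le cd^{-m}\Lambda+O(1)$ by (\ref{gamma}). Near the fibers over $\Sigma$, the function $\rho-cd^{-m}\Lambda$ is $p^*\omega_m$-psh and bounded above, so it extends across them. Hence $T_v$ has finite mass. By the Skoda--El Mir theorem, the extensions by zero of $T_v$ and $\Theta$ to any model are closed. Let $\tau$ and $\theta$ be their classes. A positive closed $(1,1)$-current on a projective surface which charges no curve has nef class \cite{Bou}. So $\tau$, $\theta$ and $M\tau-\theta$ are nef.

Put $\eps=cd^{-m}\#\Sigma$. The extension of $\rho-cd^{-m}\Lambda$ contributes an effective divisor $V$ supported over $\Sigma$, and $\int_Bdd^c\Lambda=\#\Sigma$. On an $m$-adapted model we thus have $\tau+V=L+\eps\Phi$. Since $\tau$ and $L+\eps\Phi$ are nef,
\begin{equation}\label{tau2}
0\le\tau^2\le(L+\eps\Phi)^2=2k\eps .
\end{equation}
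Let $\bar R$ be the closure of $R$, which is not a component of $V$. Using Lemma~\ref{jensen} on the normalization of $R$, we get $\int_RT_v=\int_RT$ and
\begin{equation}\label{tauR}
\tau\cdot\bar R\le\int_Rp^*\omega_m+\eps\deg R\le\int_RT+2\eps\deg R .
\end{equation}

\smallskip\noindent\emph{Step 3: $\theta=a\tau$ on every model.}
Let $\xi=\theta-a\tau$, so that $\xi\cdot\Phi=0$. Nefness gives $\theta^2\ge0$ and $0\le\theta\cdot\tau\le M\tau^2$. Hence
$$\xi^2\ge-2M^2\tau^2,\qquad|\xi\cdot\tau|\le M\tau^2 .$$
If $Y'$ dominates $Y$, then $\xi_{Y'}$ pushes forward to $\xi_Y$, and so $\xi_Y^2\ge\xi_{Y'}^2$. Taking $Y'$ to be $m$-adapted and letting $m\to\infty$, we see from (\ref{tau2}) that $\xi_Y^2\ge0$. By the Hodge index theorem, the intersection form on $\Phi^\perp\subset H^{1,1}(Y,\R)$ is negative semidefinite with kernel $\R\Phi$. Thus $\xi_Y=c_0\Phi$. The number $c_0$ does not depend on $Y$, by compatibility with push-forward. Finally $k|c_0|\le M\tau^2$ on every model, so $c_0=0$ by (\ref{tau2}).

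\smallskip\noindent\emph{Step 4: conclusion.}
The extension of $MT_v-\Theta$ pulls back to a positive measure on the normalization of $\bar R$. Its total mass is $(M-a)\,\tau\cdot\bar R$ by Step 3. Its mass over $B$ is $M\int_RT$ by Step 1. By (\ref{tauR}),
$$M\int_RT\le(M-a)\Big(\int_RT+2\eps\deg R\Big).$$
Letting $m\to\infty$ gives $a=0$.
\end{proof}

\subsection{Factorization}

We write $\cP(f)$ for the set of bounded $T_f$-psh functions on $X$.

\begin{lem}\label{factor}
Suppose $f$ has a critical point of positive height. Then there is a decomposition $f=\beta\circ\alpha$ over $\bar K$, with $a=\deg\alpha\ge2$, such that $f'=\alpha\circ\beta$ has the following properties.
\begin{itemize}
\item[(i)] It has a critical point of positive height.
\item[(ii)] After a suitable base change, and after any further one, every $u\in\cP(f)$ equals $a^{-1}u'\circ\alpha$ for some $u'\in\cP(f')$.
\end{itemize}
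\end{lem}

\begin{proof}
Let $w_0$ be the critical point. Over $\bar K$, let $f\circ p:W\to\PP^1$ be the Galois closure of $f$, with group $\Gamma$, and let $H\subset\Gamma$ be the group of $p$. Choose a point $R$ of $W$ above $w_0$. Because $f$ is ramified at $w_0$, some $\sigma\in\Gamma\setminus H$ fixes $R$. Let $H'$ be generated by $H$ and $\sigma$. By L\"uroth's theorem $W/H'\cong\PP^1$, so the tower $W/H\to W/H'\to W/\Gamma$ is a decomposition $f=\beta\circ\alpha$ with $a=[H':H]\ge2$.

After a base change, $W$ is a smooth family over $B$, all these maps and quotients are defined over $B$, and $R$ is a section with $\int_Rp^*T>0$. The current $p^*T=d^{-1}(f\circ p)^*T$ is $\Gamma$-invariant. For $u\in\cP(f)$, the functions $u\circ p$ and $u\circ p\circ\sigma$ therefore lie in $\cP(W)$, and they agree on $R$. By Proposition~\ref{unique} they are equal. So $u\circ p$ is $H'$-invariant, and $u$ is constant on the fibers of $\alpha$. Let $u'=\alpha_*u$ be the sum of $u$ over these fibers, with multiplicity. Then $u=a^{-1}u'\circ\alpha$. Push-forward by a finite map preserves plurisubharmonicity, so $u'\in\cP(f')$ by (\ref{semi}). This proves (ii).

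For (i), choose $w$ with $\beta(w)=w_0$. It is a critical point of $f'\circ f'=\alpha\circ f\circ\beta$, so $w$ or $f'(w)=\alpha(w_0)$ is critical for $f'$. Both have positive height by (\ref{semi}).
\end{proof}

\subsection{Proof of Theorem \ref{liouville}}

We may make base changes freely. We first assume that $u$ is bounded.

\smallskip\noindent\emph{Latt\`es families.}
Suppose all critical points have height zero. By Theorem~\ref{mcmullen}, after a base change there is a non-isotrivial family of elliptic curves $W$ and a double cover $p:W\to X$ under which $f$ lifts to $x\mapsto nx+x_0$, with $n^2=d$. Over a disc in $B$, use the flat (Betti) coordinates $(x_1,x_2)\in\R^2/\Z^2$ on the fibers. The form $p^*\omega-2\,dx_1\wedge dx_2$ is exact there. The pull-back of a primitive by the $m$-th iterate is $O(|n|^m)=o(d^m)$, so $p^*T=2\,dx_1\wedge dx_2$.

By Lemma~\ref{closed}, $(u\circ p)\,dx_1\wedge dx_2$ is closed. Hence $u\circ p$ agrees almost everywhere with a bounded function of $(x_1,x_2)$ which is invariant under monodromy. The monodromy group has finite index in $\mathrm{SL}_2(\Z)$, so all its nonzero orbits in $\Z^2$ are infinite. All nonconstant Fourier coefficients must then vanish, and $u$ is constant.

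\smallskip\noindent\emph{A commuting map.}
Suppose now that some critical point has positive height. Its orbit is infinite, so $f$ is not a Latt\`es map. Repeated use of Lemma~\ref{factor} gives a chain of elementary transformations $f=f^{(0)},f^{(1)},\dots$. By Theorem~\ref{pakovich}, two of its terms $f^{(i)}$ and $f^{(j)}$, $i<j$, are conjugate. Put $\tilde f=f^{(i)}$. Composing the maps $\alpha$, and using the conjugacy, we obtain rational maps $h$ and $q$ with
$$h\circ f=\tilde f\circ h,\qquad q\circ\tilde f=\tilde f\circ q,\qquad b=\deg q\ge2 .$$
Only finitely many steps are involved. So after one base change,
\begin{equation}\label{divisible}
\cP(f)\subset\frac1{\deg h}\,h^*\cP(\tilde f),\qquad
\cP(\tilde f)\subset\frac1b\,q^*\cP(\tilde f).
\end{equation}
The second inclusion can be iterated indefinitely.

Let $E$ be the exceptional set of $q$ over $\bar K$, that is, its largest finite backward invariant set. It is the set where $q^3$ is totally ramified (see the Appendix). After shrinking $B$, it therefore specializes to the exceptional set of every $q_t$. By (\ref{divisible}) and Lemma~\ref{onevar} below, each function in $\cP(\tilde f)$ is constant on the part of each fiber outside the basin of $E$.

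The finite set $\tilde f^{-1}(E)$ is backward invariant under $q$, so it lies in $E$. It follows that $h^{-1}(E)$ lies in the exceptional set of $f$. A map with one exceptional point is conjugate to a polynomial, and a map with two is conjugate to $z^{\pm d}$ and hence isotrivial. So if $f$ is not conjugate to a polynomial, then $E=\emptyset$. Whenever $E=\emptyset$, the function $u$ is constant on each fiber, and it is constant by Lemma~\ref{closed}.

\smallskip\noindent\emph{Polynomials.}
In the remaining case $f$ is a polynomial, $E$ is a single point, and $h^{-1}(E)=\{\infty\}$. Placing $E$ at infinity makes $\tilde f$, $h$ and $q$ polynomials. The escape rate $\tilde G$ of $\tilde f$ satisfies $\tilde G\circ h=(\deg h)G$ and $\tilde G\circ q=b\tilde G$. In particular it is also the escape rate of $q$.

Fix $t$, and choose $r_0$ such that the B\"ottcher coordinate of $q_t$ is defined on $\{\tilde G>r_0\}$. By (\ref{divisible}), each $v\in\cP(\tilde f)$ is invariant there under rotation by all $b^j$-th roots of unity. By upper semicontinuity it is radial, so it is a function of $\tilde G$. Using (\ref{divisible}) again, we get the same conclusion on $\{\tilde G>r_0b^{-j}\}$ for every $j$. We already know that $v$ is constant on $\{\tilde G=0\}$. Hence
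$$u(t,z)=\chi_t(G(t,z)).$$

The function $u(t,\cdot)+G(t,\cdot)$ is subharmonic on $\C$, and $G(t,\cdot)$ is harmonic where it is positive. So $\chi_t(r)+r$ is convex for $r>0$. It is nondecreasing on $[0,\infty)$ by the maximum principle, and hence continuous at $0$ by upper semicontinuity. Its slope is at most $1$, since $u$ is bounded.

For finite $r$ we have $-\min(G,r)\in\cP(f)$, and $\chi_t(r)=\pi_*(uT_r)(t)$. By Lemma~\ref{closed}, applied to rational $r$, the function $\chi_t$ equals a fixed $\chi$ for almost every $t$. So $u=\chi(G)$. Let $\lambda$ be the probability measure on $[0,\infty]$ with $\lambda([0,r])=1+\chi'(r+)$ for finite $r$. Then
$$\chi(x)=\chi(0)-\int\min(x,r)\,d\lambda(r),$$
as required.

Finally, suppose $u$ is only bounded above. Apply what we have proved to $\max(u,-M)$ and let $M\to\infty$. The property of being constant passes to this decreasing limit. So does the property of being $\chi(G)$ with $\chi$ convex, nonincreasing and $1$-Lipschitz. \qed

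\section{Appendix}

We prove here the one-variable lemma used above. It is a form of the Brolin--Lyubich theorem, and the argument is the volume estimate of Forn\ae ss and Sibony \cite{FS}.

Let $q$ be a rational map of degree $b\ge2$ with exceptional set $E$. We first recall why $E$ is the set where $q^3$ is totally ramified. Exceptional points have this property. Conversely, if $q^3$ is totally ramified at $z$, then $q$ is totally ramified at $z$, $q(z)$ and $q^2(z)$. There are at most two such points, so two of the three coincide. Each is the only preimage of its image, so $z$ lies on a totally invariant cycle.

\begin{lem}\label{onevar}
Let $\mu$ be a probability measure on $\PP^1$ with continuous local potentials. Let $v_0,v_1,\dots$ be $\mu$-subharmonic functions with $v_0=b^{-j}v_j\circ q^j$ for all $j$. Then $v_0=\sup v_0$ outside the basin of attraction of $E$.
\end{lem}

\begin{proof}
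We may assume $\sup v_0=0$, so that $\sup v_j=0$ for all $j$. The complement $Q$ of the basin is compact and invariant. On $Q$ the local degree of $q^3$ is at most $\ell=b^3-1$. So there is a $c_1>0$ such that, for spherical discs,
$$q^3\big(D(z,r)\big)\supset D\big(q^3(z),c_1r^\ell\big)\qquad(z\in Q,\ r\le1).$$
Suppose $v_0(z_0)<0$ with $z_0\in Q$. Then $v_0\le-\delta<0$ on a disc $U$ centered at $z_0$, and $v_{3j}\le-\delta b^{3j}$ on $q^{3j}(U)$. By induction, $q^{3j}(U)$ contains a disc of area at least $\exp(-c_2\ell^j)$. Therefore
$$\int e^{-v_{3j}}\,\omega\ge\exp\big(\delta b^{3j}-c_2\ell^j\big)\longrightarrow\infty ,$$
which contradicts (P1).
\end{proof}

\end{document}
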